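\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=90pt]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theoremain}{Theorem}
\renewcommand{\thetheoremain}{\Alph{theoremain}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}

\begin{document}
\title[Uncountable iterated function systems]{Uncountable iterated function systems:\\ covering and interior points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the attractor of an uncountable compact family of contracting similarities of the line is either a point or the closure of its interior. This answers a question of Hochman, and strengthens his conjecture that such an attractor has dimension one. We show that a finite subfamily already satisfies the covering condition from the theory of stable intersections, so the interior points persist under perturbation. The result holds in every dimension for similarities with irreducible linear parts, and for a class of non-conformal affine families. The covering comes from a winning strategy in a game with delayed moves.
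\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Attractors of iterated function systems are basic models for the invariant sets of hyperbolic dynamics. Some are Cantor sets and others contain open sets. When the pieces overlap, it is often hard to decide which is the case.

Several of the known ways of finding open sets in fractals rest on a covering property. This is so for Newhouse's thick Cantor sets \cite{Ne}, the blenders of Bonatti and D\'iaz \cite{BD}, and the recurrent compact sets of Moreira and Yoccoz \cite{MY}. Nassiri and Zareh Bidaki \cite{NZ} express the property as a covering condition for renormalization operators, and derive from it stable intersections in all dimensions. In these works the maps are designed or perturbed so as to obtain the covering. Here we look for it inside a given family of maps, which may not be perturbed.

Recall that a compact family $\Phi$ of affine contractions of $\R^d$ has an \emph{attractor}: the unique non-empty compact set $X$ with $X=\bigcup_{\varphi\in\Phi}\varphi(X)$. It is a point exactly when the maps have a common fixed point. The following question goes back to Hochman \cite[\S1.1]{Ho}; see also \cite{CPS}.

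\begin{question*}
Let $\Phi$ be an uncountable compact family of contracting similarities of $\R$ whose attractor $X$ is not a point. Must $X$ contain an interval?
\end{question*}

Hochman conjectured that $\dim X=1$. He proved this when $\Phi$ has positive Hausdorff dimension, and reduced the general case to the exact overlaps conjecture. The latter follows from the dimension formula in the recent preprint \cite{OAI}. Dimension does not settle the question, however: in the plane, even self-similar sets of positive measure may have empty interior \cite{CJPPS,BS}.

Interior points are known to exist under stronger hypotheses. Cheong, Pham and Shen \cite{CPS} obtain them when the Hausdorff dimension of $\Phi$ is large enough. There are also results for random systems \cite{DSSS} and for Lebesgue typical translations \cite{FF}. None of these applies to an arbitrary uncountable family, which may have dimension zero.

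We answer the question in full.

\begin{theoremain}\label{thm:A}
The attractor of an uncountable compact family of contracting similarities of $\R$ is either a point or the closure of its interior.
\end{theoremain}

Compactness is needed only to speak of the attractor, and the interior is produced by finitely many of the maps. We call a family \emph{irreducible} if its linear parts have no common invariant subspace other than $\{0\}$ and $\R^d$. On the line this is automatic.

\begin{theoremain}\label{thm:B}
Let $d\ge1$, and let $\Phi$ be an uncountable irreducible family of contracting similarities of $\R^d$ without a common fixed point. Then some finite subfamily has an attractor with non-empty interior, and so does every small perturbation of this subfamily.
\end{theoremain}

Neither uncountability nor irreducibility can be dropped (see \S\ref{sec:examples}).

\begin{corollary}\label{cor}
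\begin{enumerate}
\item Let $A\subset\R$ be uncountable and $0<|r|<1$. There is a finite set $A_0\subset A$ such that $\{\sum_{n\ge0}a_nr^n:a_n\in A_0\}$ contains an interval.
\item Let $X\subset\R$ be a self-similar set with more than one point and with empty interior. Only countably many invertible affine maps send $X$ into itself.
\end{enumerate}
\end{corollary}

\subsection{The criterion}
A finite family $\Phi_0$ satisfies the \emph{covering condition} if there are a non-empty bounded open set $U$ and a finite set $\mathcal W$ of non-empty compositions of its maps such that
\begin{equation}\label{eq:cover}
\overline U\subset\bigcup_{w\in\mathcal W}w(U).
\end{equation}
This is the condition of \cite{NZ} for the renormalization operators $w^{-1}$. Let $G(\Phi)$ be the closed subsemigroup of $\mathrm{GL}(d,\R)$ generated by the matrices $D\varphi/|\det D\varphi|^{1/d}$, $\varphi\in\Phi$. We call $\Phi$ \emph{bounded} if $\sup_\Phi\|D\varphi\|<1$ and $\sup_\Phi|\varphi(0)|<\infty$.

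\begin{theoremain}[Covering in uncountable families]\label{thm:C}
Let $\Phi$ be an uncountable, bounded, irreducible family of affine contractions of $\R^d$ without a common fixed point. If $G(\Phi)$ is a group, then a finite subfamily of $\Phi$ satisfies the covering condition.
\end{theoremain}

The hypothesis on $G(\Phi)$ always holds for similarities. It also holds for non-conformal families with $G(\Phi)\supset\mathrm{SL}(d,\R)$. It fails in the presence of a dominated splitting, and we leave that case open.

\begin{problem}
Does Theorem \ref{thm:C} hold without the hypothesis on $G(\Phi)$?
\end{problem}

\subsection{About the proofs}
We approximate a target point by a long composition of maps, and correct the error one scale at a time. Suppose that the map at depth $b^{-n}$ is replaced by another one at distance $b^{-L}$. The resulting point moves by about $b^{-n-L}$, so the replacement is a correction with \emph{delay} $L$. An uncountable family contains a binary tree of closer and closer pairs of any depth $k$. Each position in the composition can thus make $k$ corrections, and for large $k$ there are on average far more corrections than we need.

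The difficulty is that the two branches below a node have unrelated delays. The scales at which corrections will be available therefore depend on the earlier corrections, and a single scale without enough of them ruins the approximation. We overcome this in two stages. First, randomized rounding makes the error have mean nearly zero. Each position then descends the tree almost as a fair random walk, and only a small proportion of the scales is short of corrections. Second, these scales are served by reserve positions with much longer delays. A localized exponential potential shows that the reserves never run out.

The covering condition, and the use of covering in a linear group to control shapes, are taken from \cite{NZ}, which builds on \cite{MY,FNR}. The rounding lemma is the argument of Beck--Fiala \cite{BF} and B\'ar\'any--Grinberg \cite{BG}. Exponential potentials in games go back to Erd\H os and Selfridge \cite{ES}, and the passage from random to deterministic strategies is as in Spencer \cite{Sp}. The proofs below are self-contained.

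\subsection*{Organization}
Section \ref{sec:pre} extracts the trees from an uncountable family, and Section \ref{sec:cov} concerns covering conditions. In Section \ref{sec:game} we define the game and win it. Section \ref{sec:conf} realizes the game by compositions of maps. The theorems are proved in Section \ref{sec:crit}, and Section \ref{sec:examples} gives two examples.

\section{Preliminaries}\label{sec:pre}

\subsection{Basic notations}
\begin{itemize}
\item Affine maps of $\R^d$ form a vector space with norm $\|\varphi\|=|\varphi(0)|+\|D\varphi\|$. The \emph{direction} of $\Delta\neq0$ is $\Delta/\|\Delta\|$. Contractions are assumed invertible.
\item A \emph{word} is a finite sequence of maps. We also use it to denote their composition, with the first letter outermost.
\item For a word $w$, put $\rho(w)=|\det Dw|^{1/d}$ and $\widehat w=Dw/\rho(w)$.
\item A \emph{node} is a finite binary string $\nu$. Its length is $|\nu|$, and its children are $\nu0$ and $\nu1$.
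\item Distinct integers form an \emph{$H$-lacunary} family if, in increasing order, the first is at least $H$ and each is at least three times its predecessor. The positive differences of such a family are at least $H$, and those of two different pairs are at least $H$ apart.
\end{itemize}

\subsection{Uncountable families}

\begin{lemma}\label{lem:span}
Let $\Phi$ be an irreducible family of affine contractions without a common fixed point, and let $Y\neq0$ be an affine map. Then $Y(y)\neq0$ for the fixed point $y$ of some word over $\Phi$.
\end{lemma}

\begin{proof}
If $y$ is the fixed point of $w$ and $\varphi\in\Phi$, the fixed points of $\varphi w^n$ converge to $\varphi(y)$. So the affine hull of all fixed points of words is invariant under $\Phi$. It is not a point, and by irreducibility it is $\R^d$.
\end{proof}

\begin{lemma}\label{lem:dir}
Let $\Phi$ be an uncountable family of affine contractions. There is an affine map $Y$ with $\|Y\|=1$ such that, for every $\theta>0$, some non-empty set $O\subset\Phi$ has the following properties.
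\begin{enumerate}
\item The closed convex hull of $O$ is a compact set of invertible maps.
\item Every non-empty relatively open subset of $O$ contains two distinct maps whose difference has direction within $\theta$ of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
All but countably many elements of $\Phi$ are condensation points of $\Phi$. Let $O_0$ consist of those lying in a small open ball around one of them. Then $O_0$ satisfies (1) and has no isolated points.

Say that a set $S$ of directions is \emph{frequent} in a non-empty open set $O\subset O_0$ if every non-empty open subset of $O$ contains a pair whose difference has direction in $S$. The whole unit sphere is frequent in $O_0$. Suppose that $S_1\cup\dots\cup S_m$ is frequent in $O$. Then some $S_i$ is frequent in a non-empty open subset of $O$. Otherwise, shrinking $O$ successively $m$ times would give an open set with no pair in any $S_i$.

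Repeated subdivision now gives nested compact sets of directions, with diameters tending to zero, each frequent in some open set. Let $Y$ be their common point.
\end{proof}

Fix $b>1$. The \emph{delay} of an affine map $\Delta\neq0$ is the integer $L$ with $b^{-L-1}<\|\Delta\|\le b^{-L}$.

\begin{lemma}\label{lem:tree}
Let $Y,\theta,O$ be as in Lemma \ref{lem:dir}, and let $k,h,H,H'$ be positive integers.
\begin{enumerate}
\item \emph{(Tree.)} There are maps $\varphi_\nu\in O$, $|\nu|\le k$, such that the differences $\Delta_\nu=(\varphi_{\nu1}-\varphi_{\nu0})/2$, $|\nu|<k$, have directions within $\theta$ of $Y$. Their delays $L(\nu)$ are $H$-lacunary and increase along branches. Moreover,
\begin{equation}\label{eq:nest}
\|\varphi_{\nu aa'}-\varphi_{\nu a}\|\le b^{-L(\nu)-H}\qquad(|\nu|\le k-2,\ a,a'\in\{0,1\}).
\end{equation}
\item \emph{(Comb.)} There are maps $\psi,\psi_1,\dots,\psi_h\in O$ such that $\psi_i-\psi$ has direction within $2\theta$ of $(-1)^iY$, and the delays $\ell_1<\dots<\ell_h$ of these differences are $H'$-lacunary.
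\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take any $\varphi_\emptyset\in O$ and treat the nodes in order of length. Choose the pair $\varphi_{\nu0},\varphi_{\nu1}$ by Lemma \ref{lem:dir}, in a neighbourhood of $\varphi_\nu$ that is small enough in terms of all earlier choices.

For (2), choose successively $h$ pairs $\chi_i^-,\chi_i^+$, with the direction of $\chi_i^+-\chi_i^-$ within $\theta$ of $Y$. Put $\psi_i=\chi_i^+$ for even $i$ and $\psi_i=\chi_i^-$ for odd $i$. Take the next pair in a very small neighbourhood of the other member of the $i$-th pair, and let $\psi$ be the other member of the last pair. The assertions hold if the neighbourhoods are small enough.
\end{proof}

\section{The covering conditions}\label{sec:cov}

\begin{lemma}\label{lem:cover}
If $\Phi_0$ satisfies \eqref{eq:cover}, its attractor contains $\overline U$. The condition persists under small perturbations of $\Phi_0$.
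\end{lemma}

\begin{proof}
Let $x\in\overline U$. Iterating \eqref{eq:cover} gives $w_1,w_2,\ldots\in\mathcal W$ with $x\in w_1\cdots w_n(\overline U)$ for every $n$. These sets shrink to a point of the attractor.

Next, $\overline U$ is a union of compact sets $E_w$, $w\in\mathcal W$, with $w^{-1}(E_w)\subset U$. These finitely many inclusions are open conditions.
\end{proof}

\subsection{Covering in linear groups}
The next lemma allows us to steer the linear part of a word.

\begin{lemma}\label{lem:steer}
Suppose that $G=G(\Phi)$ is a group. Let $\mathcal K\subset G$ be compact, $g'\in G$ and $\theta>0$. There is a finite set $\mathcal S$ of non-empty words such that every $g\in\mathcal K$ satisfies $\|g\widehat s-g'\|<\theta$ for some $s\in\mathcal S$.
\end{lemma}

\begin{proof}
The matrices $\widehat s$ are dense in $G$, and $g^{-1}g'\in G$. So the open sets $\{g:\|g\widehat s-g'\|<\theta\}$ cover $\mathcal K$. Take a finite subcover.
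\end{proof}

\section{A game with delays}\label{sec:game}

\subsection{The rules}
Fix $b>1$ and compact convex sets $C_1,\dots,C_d\subset\R^d$. Assume that there is $c>0$ with the following property:
\begin{equation}\label{eq:span}
\text{for every unit vector $\xi$ there is $j$ such that }|\langle\xi,v\rangle|\ge c\text{ for all }v\in C_j.
\end{equation}
By convexity, $\langle\xi,v\rangle$ then has constant sign on that $C_j$.

The game also depends on a number $\eta>0$, on $2$-lacunary delays $L(\nu)$, $|\nu|<k$, which increase along branches, and on positive integers $\ell_1<\dots<\ell_h$. Put $W=2\max L(\nu)$. The game is played in steps $t\ge t_0$, where $t_0>\ell_h$ is a multiple of $W$. The steps in $J_q=[qW,(q+1)W)$ form \emph{round} $q$. The player has two kinds of pieces.

\begin{itemize}
\item \emph{Walkers.} For each round $q$, each integer $n\in[qW-W/2,(q+1)W)$ and each \emph{class} $j\in\{1,\dots,d\}$, a walker $(q,n,j)$ occupies a node $\nu$ with $|\nu|\le k$. It is \emph{active} if $|\nu|<k$ and $n+L(\nu)<(q+1)W$. It is then \emph{due} at step $n+L(\nu)$. The player chooses the initial nodes of these walkers at the beginning of round $q-1$, or before the play for the first round. None may be due before step $qW$.
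\item \emph{Reserves.} For each integer $n\ge0$ there is a reserve $n$. It may be used at most once, at one of the steps $n+\ell_1,\dots,n+\ell_h$.
\end{itemize}

The state is a vector $z_t\in\R^d$. Step $t$ has three parts.
\begin{enumerate}
\item The opponent announces the vectors for step $t+1$. A walker of class $j$ due at that step receives a vector in $C_j$. For each $i$, the reserve $t+1-\ell_i$, if unused, receives one vector in each of $(-1)^iC_1,\dots,(-1)^iC_d$. (The vectors for step $t_0$ are announced before the play.)
\item The player gives each walker due at step $t$ a coefficient $e\in\{-1,1\}$, and moves it from its node $\nu$ to $\nu0$ or $\nu1$ accordingly. She may also use some of the unused reserves $t-\ell_i$, giving each of their vectors a coefficient $e\in\{0,1\}$.
\item The opponent chooses $\zeta_t$ with $|\zeta_t|\le\eta$, and
\begin{equation}\label{eq:state}
z_{t+1}=b\Big(z_t-\sum ev\Big)+\zeta_t,
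\end{equation}
where the sum runs over the vectors $v$ given a coefficient in (2).
\end{enumerate}
The due steps of a walker are at least $2$ apart. Hence the walkers due at step $t+1$ are already determined in part (1) of step $t$.

\begin{proposition}\label{prop:game}
There are $R,N,k,\eta$, depending only on $b,C_1,\dots,C_d$, with the following property. Let $h\ge4N$ be a multiple of $4$ with $2^h\ge4W$, and let $\ell_1,\dots,\ell_h$ be $2W$-lacunary. If $|z_{t_0}|\le R$, then the player has a deterministic strategy which keeps $|z_t|\le R$ forever and uses at most $2N$ reserves at each step.
\end{proposition}

The rest of this section proves the proposition. Let $c'$ be the largest norm of a vector in $\bigcup C_j$. Put
\[
R=2bdc'+1,\qquad N=\lceil R/c\rceil,\qquad A=10^4,\qquad\varepsilon=\frac1{256AN},\qquad\eta=k^{-2}.
\]
The integer $k$ is fixed in Lemma \ref{lem:round}. A step is \emph{good} if at least $N$ walkers of each class are due, and \emph{bad} otherwise.

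\subsection{One round}

\begin{lemma}\label{lem:round}
The following holds if $k$ is large enough in terms of $d$ and $N$. Let weights $\mu(t)\ge0$, $t\in J_q$, be known when the initial nodes of round $q$ are chosen. Assume that $|z_{qW}|\le R$. Assume also that at each bad step $t\in J_q$ the player is handed $2N$ unused reserves $t-\ell_i$, half of them with $i$ even and half with $i$ odd. Then she has a deterministic strategy, using no other reserves, which ensures that $|z_{t+1}|\le R$ for all $t\in J_q$ and that
\begin{equation}\label{eq:weights}
\sum_{t\in J_q\text{ bad}}\mu(t)\le\varepsilon\sum_{t\in J_q}\mu(t).
\end{equation}
\end{lemma}

\begin{proof}
\emph{A random strategy.} To place the walker $(q,n,j)$, descend from the root by independent fair coin tosses. Stop at the first node $\nu$ with $|\nu|=k$ or $n+L(\nu)\ge qW$.

At step $t$, suppose that $|z_t|\le R$. We first choose real coefficients $m$ with $\sum mv=z_t$, where $m\in[-1,1]$ for walkers and $m\in[0,1]$ for reserves.

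If the step is good, select in each class the $N$ due walkers with the smallest $n$. Let $\bar v_j\in C_j$ be the average of their vectors, and let $M$ be the matrix with columns $\bar v_j$. By \eqref{eq:span}, $\|M^{-1}\|\le1/c$. Give the selected walkers of class $j$ the coefficient $m=(M^{-1}z_t)_j/N$, and the others $m=0$.

If the step is bad, give all walkers $m=0$. Averaging over the reserves of each parity gives vectors $\bar v_j^{\,\pm}\in\pm C_j$. By \eqref{eq:span}, their convex hull contains the ball of radius $c$ about the origin. Since $|z_t|\le cN$, we can write $z_t=N\sum m_j^\pm\bar v_j^{\,\pm}$ with $m_j^\pm\in[0,1]$. Give the coefficient $m_j^\pm$ to each of the $N$ vectors that were averaged in $\bar v_j^{\,\pm}$.

In both cases, Lemma \ref{lem:rounding} provides random legal coefficients $e$ with $\E e=m$ and $|\sum(e-m)v|\le2dc'$. The player uses these. By \eqref{eq:state}, $|z_{t+1}|\le R$.

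\smallskip
\emph{The walkers are almost unbiased.} Fix a deterministic strategy of the opponent. It may choose $z_{qW}$, the reserves, the vectors and the errors $\zeta_t$ in view of all earlier moves. Let $\mathcal F_t$ be the history up to the end of part (1) of step $t$. By \eqref{eq:state},
\[
|\E(z_{t+1}\mid\mathcal F_t)|\le\eta .
\]
Suppose that $t,t+1\in J_q$, and consider a walker due at step $t+1$. Its coefficient $m$ has the form $\langle\lambda,z_{t+1}\rangle$, where $\lambda$ is $\mathcal F_t$-measurable and $|\lambda|\le1/(cN)\le1$. Therefore, given $\mathcal F_t$,
\begin{equation}\label{eq:fair}
\text{it moves to each child with probability between }\tfrac{1-\eta}2\text{ and }\tfrac{1+\eta}2 .
\end{equation}

\smallskip
\emph{Bad steps are unlikely.} Fix $s\in J_q$ and a class $j$. For $|\nu|<k$, let $E_\nu$ be the event that the walker $(q,s-L(\nu),j)$ visits $\nu$. It is then due at step $s$. Different nodes refer to different walkers.

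The event $E_\nu$ prescribes one decision at each proper ancestor $\nu'$ of $\nu$. Put $t(\nu,\nu')=s-L(\nu)+L(\nu')$. This decision is a fair coin toss if $t(\nu,\nu')<qW$, and is made at step $t(\nu,\nu')$ otherwise. By lacunarity, the numbers $t(\nu,\nu')$ of different pairs are at least $2$ apart. In particular, at most one node $\nu$ involves a decision at the first step $qW$. We discard that node.

For the remaining nodes, we apply \eqref{eq:fair} to the decisions in chronological order. This is legitimate because decisions made at steps up to $t-1$ are $\mathcal F_t$-measurable. For $\nu\ne\tilde\nu$ we obtain
\[
(1-\eta)^k\le2^{|\nu|}\Prob(E_\nu)\le(1+\eta)^k,\qquad
\Prob(E_\nu\cap E_{\tilde\nu})\le2^{-|\nu|-|\tilde\nu|}(1+\eta)^{2k}.
\]
The sum of $2^{-|\nu|}$ over these nodes lies in $[k-1,k]$, and $\eta=k^{-2}$. Hence $S=\sum\mathbf 1_{E_\nu}$ satisfies $\E S=k+O(1)$ and $\E S^2\le k^2+O(k)$, with absolute constants. By Chebyshev's inequality, $\Prob(S<N)=O(1/k)$ once $k$ is large in terms of $N$. Summing over the classes, we can fix $k$ so that every step of the round is bad with probability at most $\varepsilon$.

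\smallskip
\emph{A deterministic strategy.} Restrict the player to the finitely many moves which have positive probability under the random strategy. The round is then a game of bounded length with perfect information. By backward induction, either the player has a deterministic strategy ensuring \eqref{eq:weights}, or the opponent has one which makes \eqref{eq:weights} fail against all her moves. The second case is impossible, since against any such strategy the expected value of the left side of \eqref{eq:weights} is at most the right side.
\end{proof}

\subsection{The reserves never run out}

\begin{proof}[Proof of Proposition \ref{prop:game}]
The reserve $s-\ell_i$, which could serve step $s$, may be used earlier at a step $s-\ell_i+\ell_{i'}$ with $i'<i$. For $s\in\Z$, let
\begin{itemize}
\item $\alpha_q(s)$ be the number of reserves $s-\ell_i$ used in this way before round $q$;
\item $\beta_q(s)$ be the number of pairs $i'<i$ with $s-\ell_i+\ell_{i'}\ge qW$.
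\end{itemize}
Define
\[
Z_q(s)=A^{\alpha_q(s)}(1+1/h)^{\beta_q(s)} .
\]
In the first round, $Z_q(s)\le(1+1/h)^{h^2/2}\le\exp(h/2)$.

Round $q$ changes $Z_q(s)$ only for $s$ in
\[
\mathcal T_q=\{t-\ell_{i'}+\ell_i:\ t\in J_q,\ i'<i\}.
\]
By lacunarity, each element of $\mathcal T_q$ has only one such representation, and $\mathcal T_q\cap\mathcal T_{q-1}=\emptyset$. For $s=t-\ell_{i'}+\ell_i\in\mathcal T_q$, the value $Z_q(s)$ is multiplied by $h/(h+1)$. It is further multiplied by $A$ if the reserve $t-\ell_{i'}$ is used at step $t$.

For $t\in J_q$, give the reserve $t-\ell_{i'}$ the weight $\sum_{i>i'}Z_q(t-\ell_{i'}+\ell_i)$, and let $\mu(t)$ be the sum of these $h$ weights. Thus
\[
\Omega:=\sum_{t\in J_q}\mu(t)=\sum_{s\in\mathcal T_q}Z_q(s).
\]
Since $\mathcal T_q\cap\mathcal T_{q-1}=\emptyset$, the weights are known at the beginning of round $q-1$.

Assume inductively that $\alpha_q\le h/4$ everywhere. Since $\ell_i-\ell_{i'}\ge2W$ for $i'<i$, the number $\alpha_q(t)$ counts all reserves $t-\ell_i$ used before a step $t\in J_q$. So at least $h/4\ge N$ reserves of each parity are unused at that step. At a bad step, use the $N$ lightest of each parity. Their total weight is at most $4N\mu(t)/h$. The player follows Lemma \ref{lem:round} with these reserves. By \eqref{eq:weights}, the values $Z_q(s)$ which get multiplied by $A$ have sum at most $4N\varepsilon\Omega/h$.

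To continue the induction, we localize this estimate. For $x,s\in\Z$, put
\[
\gamma_x(s)=\sum2^{-|p_0|/W-|p_1|-\dots-|p_h|},
\]
where the sum runs over all $(p_0,\dots,p_h)\in\Z^{h+1}$ with $s=x+p_0+\sum_{i\ge1}p_i\ell_i$. Then $\gamma_x(x)\ge1$ and $\sum_s\gamma_x(s)\le4W\cdot3^h$. Two elements of $\mathcal T_q$ differ by $p_0+\sum p_i\ell_i$ with $|p_0|<W$ and $\sum_{i\ge1}|p_i|\le4$. Hence $\gamma_x$ varies on $\mathcal T_q$ by a factor of at most $32$. Let $\gamma$ be its minimum there, and put $\Psi_q(x)=\sum_s\gamma_x(s)Z_q(s)$. Then
\[
\Psi_{q+1}(x)-\Psi_q(x)\le\gamma\,\Omega\Big(32A\,\frac{4N\varepsilon}h-\frac1{h+1}\Big)
=\gamma\,\Omega\Big(\frac1{2h}-\frac1{h+1}\Big)\le0 .
\]
So $\Psi_{q+1}(x)$ is at most its value in the first round. Consequently, for every $x$,
\[
A^{\alpha_{q+1}(x)}\le\Psi_{q+1}(x)\le4W\cdot3^h\exp(h/2)\le2^h5^h=A^{h/4}.
\]
This gives $\alpha_{q+1}\le h/4$ and completes the induction.
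\end{proof}

\section{Configurations and renormalizations}\label{sec:conf}

Let $\Phi$ satisfy the hypotheses of Theorem \ref{thm:C}, and put $G=G(\Phi)$. Fix a closed ball $B$ about the origin which every map of $\Phi$ sends into itself.

\subsection{Choice of constants}
Take $Y$ from Lemma \ref{lem:dir}. By Lemma \ref{lem:span}, choose a word whose fixed point $y$ satisfies $Y(y)\ne0$. By irreducibility, there are $g_1,\dots,g_d\in G$ such that the vectors $u_j=g_jY(y)$ form a basis. Choose $\theta_0>0$ with $\max_j|\langle\xi,u_j\rangle|\ge2\theta_0$ for all unit vectors $\xi$. Then choose $\theta\in(0,1/2)$ so that
\begin{equation}\label{eq:theta}
|gY'(y')-u_j|\le\theta_0\quad\text{if }\|g-g_j\|\le2\theta,\ \|Y'-Y\|\le2\theta,\ |y'-y|\le\theta .
\end{equation}
Let $O$ be given by Lemma \ref{lem:dir} for this $\theta$. Let $\tau$ be a power of the word above such that $\tau(B)$ lies within $\theta$ of $y$.

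Choose a compact set $\mathcal K\subset G$ containing
\begin{itemize}
\item all $g\in G$ with $\|g-I\|\le1$;
\item all products $g\,\widehat\varphi\,\widehat\tau$ with $\varphi\in O$, $g\in G$ and $\|g-g_j\|\le\theta$ for some $j$.
\end{itemize}
By Lemma \ref{lem:steer}, one finite set $\mathcal S$ of words steers every element of $\mathcal K$ to within $\theta$ of each of $I,g_1,\dots,g_d$. Let $\rho_0\in(0,1)$ be a lower bound for $\rho$ on $\mathcal S\cup\{\tau\}\cup O$. Put
\[
b=4\rho_0^{-9d-1},\qquad C_j=\{\sigma(u_j+u):\ b^{-2}\le\sigma\le2,\ |u|\le\theta_0\}.
\]
Each $C_j$ is the convex hull of two balls, and \eqref{eq:span} holds with $c=b^{-2}\theta_0$. Take $R,N,k,\eta$ from Proposition \ref{prop:game}.

Let $H\ge2$ be a large integer. Choose a tree as in Lemma \ref{lem:tree}(1); this determines $W\ge2H$. Then choose $h$ as in Proposition \ref{prop:game}, and a comb as in Lemma \ref{lem:tree}(2) with $H'=2W$. The constants in $O(\cdot)$ below may depend on $k$ and on the earlier choices. They do not depend on $H$, the tree, the comb or the step.

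\subsection{The word of a position}
To each position of the game we attach a word made of \emph{blocks} numbered $0,1,\dots$. At the beginning of step $t$, the last block has number $t+H-1$. Block $n$ has three \emph{slots} of each class $j$. One belongs to the reserve $n$. The other two belong to the walkers $(q,n,j)$, of which there are at most two. The letters in the slots are as follows.
\begin{itemize}
\item An active walker at $\nu$ has the letter $\bar\varphi_\nu=(\varphi_{\nu0}+\varphi_{\nu1})/2$. An inactive walker at $\nu$ has the letter $\varphi_\nu$.
\item A slot of the reserve $n$ has the letter $\psi$. This is replaced by $\psi_i$ if the reserve is used at step $n+\ell_i$ and its vector of that class gets the coefficient $1$.
\item A slot which belongs to no piece has the letter $\psi$.
\end{itemize}
All these letters are contractions preserving $B$. The midpoints $\bar\varphi_\nu$ need not belong to $\Phi$. Replacing each of them by $\varphi_{\nu0}$ gives the \emph{nominal word}, which is a word over $\Phi$.

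The blocks up to $t_0+H-1$ are written before the play, and block $t+H$ is written at the end of step $t$. Since $H\le W/2$, the initial nodes of the walkers in a block are known by then.

To write block $n$, we require the nominal word $P$ formed by the earlier blocks to satisfy
\begin{equation}\label{eq:start}
\|\widehat P-I\|\le1,\qquad\tfrac12\rho_0b^{-n}\le\rho(P)\le2b^{-n}.
\end{equation}
This holds for $n=0$, when $P$ is empty. We append $3d$ groups of the form
\[
s\ \square\ \tau,
\]
one for each slot $\square$. For a slot of class $j$, the word $s\in\mathcal S$ is chosen so that the nominal prefix ending with $s$ has its normalized derivative within $\theta$ of $g_j$. After these groups, the nominal word has $\rho\ge\frac12\rho_0^{9d+1}b^{-n}=2b^{-n-1}$. We then append words of $\mathcal S$, each steering to within $\theta$ of $I$, until $\rho\le b^{-n-1}$ for the first time. The block has bounded length. Only the letters in its slots will ever change.

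For a prefix $P$ ending in block $n$, let $P^*$ be the corresponding nominal prefix at the moment when block $n$ is written. The matrices $\widehat{P^*}$ lie in a fixed compact set, and $\rho(P^*)$ is comparable to $b^{-n}$.

\begin{lemma}[Control of shape]\label{lem:shape}
If $H$ is large, then \eqref{eq:start} always holds when it is required. At every later moment, each prefix $P$ of the actual or the nominal word satisfies
\[
DP=(I+E)\,DP^*,\qquad\|E\|=O(Hb^{-H}).
\]
\end{lemma}

\begin{proof}
From the beginning of step $t$ on, any change in a slot of block $n'$ involves a delay of at least $\max(H,t-n')$. By \eqref{eq:nest}, the actual and nominal letters in that slot therefore stay within $O(b^{-\max(H,t-n')})$ of the present nominal letter. Block $n$ is written when $t\ge n-H$. So, for a prefix $P$ ending in block $n$, the letters of $P$ and $P^*$ differ in total by
\[
O\Big(\sum_{n'\le n}b^{-\max(H,\,n-H-n')}\Big)=O(Hb^{-H}).
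\]

We use induction on $n$, with the hypothesis $\|E\|\le1/2$ for the earlier blocks. Then every prefix $Q$ of $P^*$ has $\|DQ\|\,\|(DQ)^{-1}\|=O(1)$. Pass from $P^*$ to $P$ by changing one letter at a time, from right to left. Replacing the letter $\varphi$ after $Q$ by $\varphi'$ multiplies the derivative on the left by
\[
DQ\,D\varphi'\,(D\varphi)^{-1}(DQ)^{-1}=I+O(\|\varphi'-\varphi\|).
\]
The product of these factors is $I+O(Hb^{-H})$, which closes the induction for large $H$.

At the end of block $n$ we have $\|\widehat{P^*}-I\|\le\theta$ and $\rho_0b^{-n-1}\le\rho(P^*)\le b^{-n-1}$. So \eqref{eq:start} holds for $n+1$.
\end{proof}

\subsection{The moves}
Let $V_t$ be the image of $0$ under the actual word at the beginning of step $t$. Write this word as $P\,\square\,P'$, where $\square$ is a slot. Adding an affine map $\Delta$ to the letter in the slot moves the image of $0$ by exactly $DP\cdot\Delta(P'(0))$.

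This tells us which vectors the opponent should announce for step $t+1$. For a slot of class $j$ in block $n$, he announces
\begin{equation}\label{eq:vector}
v=b^{t+1}\,DP\cdot\Delta(P'(0)).
\end{equation}
Here $\Delta=\Delta_\nu$ for a walker at $\nu$ due at step $t+1$, and $\Delta=\psi_i-\psi$ for the reserve $n=t+1-\ell_i$. The vectors for step $t_0$ are computed in the same way from the initial word.

\begin{lemma}\label{lem:moves}
If $H$ is large, these announcements are legal. If at most $2N$ reserves are used at each step, then
\[
\Big|b^{t+1}(V_{t+1}-V_t)-b\sum ev\Big|\le\eta/2 ,
\]
where the sum is the one in \eqref{eq:state}.
\end{lemma}

\begin{proof}
In \eqref{eq:vector}, the delay of $\Delta$ is $t+1-n$, and $b^{-n-1}\le\rho(P^*)\le2b^{-n}$. Hence $b^{t+1}\rho(P^*)\|\Delta\|\in[b^{-2},2]$. By Lemma \ref{lem:shape}, $DP/\rho(P^*)$ is within $2\theta$ of $g_j$. The word $P'$ begins with $\tau$, so $|P'(0)-y|\le\theta$. Now \eqref{eq:theta} gives $v\in C_j$ for a walker and $v\in(-1)^iC_j$ for a reserve.

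At most $d2^k+2dN$ letters change in a step, each by $O(b^{-H})$. We make these changes one at a time. Consider a move at step $t$ in a slot of block $n$, so that $n\le t-H$. Between the announcement of its vector and its execution, $O(1)$ other letters change and at most one block is appended. By Lemma \ref{lem:shape} and the computation in its proof, both $b^nDP$ and $P'(0)$ change by $O(b^{-H})$ in this time.

By \eqref{eq:nest}, the move of a walker adds $e\Delta_\nu+O(b^{-L(\nu)-H})$ to its letter. The move of a reserve adds exactly $e(\psi_i-\psi)$. In either case, the image of $0$ moves by $b^{-t}(ev+O(b^{-H}))$. Finally, appending block $t+H$ moves it by $O(b^{-t-H})$. The left side of the asserted inequality is therefore $O(b^{-H})$.
\end{proof}

We now fix $H$ large enough for both lemmas, together with the tree and the comb.

\section{The covering criterion}\label{sec:crit}

\begin{proof}[Proof of Theorem \ref{thm:C}]
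Let the player follow the strategy of Proposition \ref{prop:game}, and let the opponent announce the vectors \eqref{eq:vector}. We allow him to choose \emph{targets} $x_t\in\R^d$, subject to
\begin{equation}\label{eq:target}
x_{t_0}=V_{t_0},\qquad|x_{t+1}-x_t|\le\tfrac12\eta\,b^{-t-1}.
\end{equation}
By Lemma \ref{lem:moves}, the vectors $z_t=b^t(x_t-V_t)$ satisfy \eqref{eq:state} with $|\zeta_t|\le\eta$. So this is a legal play, and
\begin{equation}\label{eq:close}
|x_t-V_t|\le Rb^{-t}\qquad\text{for all }t\ge t_0 .
\end{equation}

Let $F_t$ be the prefix formed by the blocks $n<t-\ell_h$ at the beginning of step $t$. These blocks contain no active walker and will not change again. Thus $F_{t+1}=F_tw$, where $w$ is a block in its final form. Such a block has bounded length. Its letters come from $\mathcal S$, $\tau$, the tree and the comb. Hence the possible blocks $w$ form a finite set $\mathcal W$ of words over a finite subfamily $\Phi_0\subset\Phi$. By Lemma \ref{lem:shape}, there is a constant $C$, independent of $t$ and of the play, such that
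\begin{equation}\label{eq:F}
\|DF_t\|\le Cb^{-t},\qquad\|(DF_t)^{-1}\|\le Cb^{t}.
\end{equation}

Let $\Lambda$ be the set of all renormalized targets $F_t^{-1}(x_t)$, for all $t\ge t_0$ and all such plays. We have $F_t^{-1}(V_t)\in B$, so $\Lambda$ is bounded by \eqref{eq:close} and \eqref{eq:F}.

Put $\delta=\eta/(2bC)$, and suppose that $|p-F_t^{-1}(x_t)|\le\delta$ for some play and some $t$. By \eqref{eq:F}, the choice $x_{t+1}=F_t(p)$ satisfies \eqref{eq:target}. Continuing the play with this choice, we get
\[
w^{-1}(p)=F_{t+1}^{-1}(x_{t+1})\in\Lambda
\]
for some $w\in\mathcal W$. Let $U$ be the open $\delta/2$-neighbourhood of $\Lambda$. Every point of $\overline U$ is within $\delta$ of a point of $\Lambda$, and therefore
\[
\overline U\subset\bigcup_{w\in\mathcal W}w(\Lambda)\subset\bigcup_{w\in\mathcal W}w(U).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The algebra generated by the linear parts is finite-dimensional, so some finite subfamily is irreducible. Enlarge it to a finite subfamily without a common fixed point. Since $\Phi$ is a countable union of bounded families, it also has an uncountable bounded subfamily. Let $\Phi'$ be the union of these two subfamilies.

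The set $G(\Phi')$ is a closed subsemigroup of the compact group $\mathrm O(d)$, and hence a group. Apply Theorem \ref{thm:C} to $\Phi'$, and then Lemma \ref{lem:cover}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose that the attractor $X$ is not a point. It contains the attractor of every finite subfamily, so it has an interior point by Theorem \ref{thm:B}. Every point of $X$ lies in sets $w(X)\subset X$ of arbitrarily small diameter, and each of them has an interior point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), apply Theorem \ref{thm:B} to the maps $x\mapsto rx+a$, $a\in A$.

For (2), suppose that uncountably many invertible affine maps send $X$ into itself. They all have ratio at most one. Composing them with one generator of $X$ gives uncountably many contractions sending $X$ into itself. Together with the generators, they have no common fixed point. The attractor provided by Theorem \ref{thm:B} is then contained in $X$, a contradiction.
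\end{proof}

\section{Examples}\label{sec:examples}

\subsection{A countable family}
The maps $x\mapsto x/10+a$, with $a\in\{0\}\cup\{10^{-n}:n\ge0\}$, form an infinite compact family. Each point of its attractor has the form $\sum_{i\ge0}c_i10^{-i}$, with non-negative integers satisfying $c_0+\dots+c_m\le m+1$ for all $m$. There are at most $4^{m+1}$ choices of $(c_0,\dots,c_m)$, and the remaining terms have sum $O((m+1)10^{-m})$. The attractor therefore has dimension at most $\log4/\log10<1$.

\subsection{A reducible family}
Consider the maps $(x,y)\mapsto(x/3+a,\,y/3+a')$, with $a\in[0,2/3]$ and $a'\in\{0,2/3\}$. They form an uncountable compact family without a common fixed point. The attractor is the product of $[0,1]$ with the middle-third Cantor set, and has empty interior.

\appendix

\section{A rounding lemma}

\begin{lemma}\label{lem:rounding}
Let $v_1,\dots,v_n\in\R^d$ have norm at most $c'$. Let each $I_i$ be $[0,1]$ or $[-1,1]$, and let $m\in\prod I_i$. There is a random vertex $e$ of $\prod I_i$ such that $\E e=m$ and, with probability one, $|\sum(e_i-m_i)v_i|\le2dc'$.
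\end{lemma}

\begin{proof}
Consider the polytope of all $m'\in\prod I_i$ with $\sum m_i'v_i=\sum m_iv_i$. A vertex $m'$ of it has at most $d$ coordinates in the interiors of their intervals. Indeed, a linear relation among the corresponding vectors $v_i$ would give a segment through $m'$ inside the polytope.

Choose a random vertex $m'$ of this polytope with mean $m$. Then round each of its interior coordinates to an endpoint, at random, preserving its mean. At most $d$ coordinates change, each by at most $2$.
\end{proof}

\end{document}
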